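\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern,microtype}
\usepackage[left=28mm,right=28mm,top=34mm,bottom=36mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\titleformat{\section}{\normalfont\large\scshape\centering}{\thesection.}{.65em}{}
\titleformat{\subsection}{\normalfont\normalsize\bfseries}{\thesubsection.}{.6em}{}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*,topsep=.5em,itemsep=.3em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{unnumberedremark}{Remark}

\newcommand{\Z}{\mathbf Z}
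\newcommand{\Q}{\mathbf Q}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fT}{\mathfrak T}
\newcommand{\bF}{\overline F}
\newcommand{\bN}{\overline N}
\newcommand{\RG}{R\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\begin{center}
{\Large\bfseries Integral Hodge Decomposition\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove an integral form of Deligne's theorem on the Hodge--de Rham
spectral sequence. For a smooth proper family of relative dimension $d$
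over a smooth $\Z$-algebra, the attaching maps of the Hodge filtration are
killed by $T_d\,d!$, where $T_d$ is the $d$th Todd number. The same integer
controls the failure of local freeness. No prime is inverted, and nothing is
assumed about the torsion in cohomology.

In total degree $n$ the differentials are killed by $T_n\,n!$, in every
dimension and after every base change. The results extend to rings of
integers, with a factor given by the different. The proof uses the
Frobenius and the Sen operator on prismatic cohomology.

We also show that the optimal integer $c(d)$ satisfies
$d\log d-O(d)\le\log c(d)\le 2d\log d+O(d)$.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

Deligne gave the Hodge theorem a form that makes sense over any ring. Let
$X$ be a smooth proper scheme over a ring $\Lambda$. If $\Lambda$ contains
$\Q$, the spectral sequence
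\begin{equation}\label{eq:ss}
 E_1^{i,j}=H^j(X,\Omega^i_{X/\Lambda})\ \Longrightarrow\
 H^{i+j}_{\dR}(X/\Lambda)
\end{equation}
degenerates at the first page, and its terms are locally free and commute
with base change \cite[Th\'eor\`eme~5.5]{Deligne}. Now suppose that
$\Lambda$ is smooth over $\Z$. The theorem applies to $\Lambda\otimes\Q$,
so the differentials of \eqref{eq:ss} have finite order. It gives no
bound on this order, and the torsion of the groups $E_1^{i,j}$ can have
arbitrarily large exponent in a fixed dimension. The problem we consider is
whether Deligne's theorem holds over $\Z$ with denominators that do not
depend on $X$. We prove that it does, and we give the denominators.

At a prime $p$ that is large compared with the dimension no denominator is
needed. This is the range of the theorems of Fontaine--Messing, Kato and
Faltings \cite{FM,Kato,Faltings}. Deligne and Illusie proved that a smooth
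proper variety over a perfect field $k$ that lifts to $W_2(k)$ has no
differentials in total degree less than $p$ \cite{DI}, and their method
also treats families \cite{Illusie}. Min \cite{Min} and Li \cite{Li}
allow a ramified base, provided that the product of the dimension and the
ramification index is less than $p-1$. Some restriction on $p$ is necessary
for exact degeneration. Answering a question of Deligne and Illusie, Petrov
constructed for every $p$ a smooth projective scheme of relative dimension
$p+1$ over $W(\overline\Fp)$ for which the spectral sequence of the special
fibre does not degenerate \cite{Petrov}.

The results closest to ours that hold at every prime concern prismatic
cohomology. The Sen operator of Drinfeld and Bhatt--Lurie acts on the
graded pieces of the conjugate filtration by distinct integers
\cite{Drinfeld,BL}, which bounds the order of the differentials in the
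conjugate spectral sequence of Hodge--Tate cohomology. Li and Liu found a
Frobenius constraint on the annihilator of the $u$-power torsion in
Breuil--Kisin cohomology \cite{LiLiu}. Gabber and Li bounded the exponent of
this torsion in terms of the degree and the ramification, and used their
bound to compare crystalline and \'etale torsion \cite{GabberLi}. The
classical passage from the conjugate filtration to the Hodge filtration is
a comparison of lengths. That comparison does not give a uniform bound when
the differentials are nonzero, because its error grows with the number of
generators of the cohomology. We replace it by a construction that lifts one
class at a time.

\subsection{The decomposition theorem}

In the derived category $D(\Lambda)$ put
\[
 F^i=\RG(X,\Omega^{\ge i}_{X/\Lambda}),\qquad
 \bF^i=\RG(X,\Omega^i_{X/\Lambda})[-i].
\]
The Hodge filtration is described by the triangles
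\begin{equation}\label{eq:attaching}
 F^{i+1}\longrightarrow F^i\xrightarrow{\ q_i\ }\bF^i
 \xrightarrow{\ \kappa_i\ }F^{i+1}[1].
\end{equation}
It splits if and only if all the attaching maps $\kappa_i$ vanish. For
$0\le i\le w$ put
\begin{equation}\label{eq:constant}
 T_w=\prod_{p\ \mathrm{prime}}p^{\lfloor w/(p-1)\rfloor},\qquad
 C_{w,i}=T_w\,i!\,(w-i)!.
\end{equation}
The integer $T_w$ is the denominator of the $w$th Todd polynomial
\cite[Lemma~1.7.3]{Hirzebruch}. Every $C_{w,i}$ divides $T_w\,w!$.

\begin{theorem}[Integral Hodge decomposition]\label{thm:main}
Let $\Lambda$ be a smooth $\Z$-algebra, let $X$ be smooth and proper over
$\Lambda$ of relative dimension at most $d$, and let $0\le i\le d$.
\begin{enumerate}
\item There is a morphism $\theta_i\colon\bF^i\to F^i$ in $D(\Lambda)$ with
$q_i\theta_i=C_{d,i}\id$. Equivalently, $C_{d,i}\kappa_i=0$.
\item Multiplication by $C_{d,i}$ on $\RG(X,\Omega^i_{X/\Lambda})$ factors
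in $D(\Lambda)$ through $P\otimes^L_{\Z}\Lambda$, for some perfect complex
$P$ of abelian groups.
\end{enumerate}
\end{theorem}

After tensoring with $\Q$, part~(a) is the degeneration in Deligne's theorem
and part~(b) is the local freeness. Integrally, the sum of the $\theta_i$ is
a filtered morphism
\[
 \bigoplus_{i=0}^d\RG(X,\Omega^i_{X/\Lambda})[-i]\longrightarrow
 \RG_{\dR}(X/\Lambda)
\]
that multiplies the $i$th graded piece by $C_{d,i}$. It is an isomorphism
at the primes $p>d+1$. At the remaining primes part~(b) has the following
consequence.

\begin{corollary}\label{cor:support}
Every element of $H^j(X,\Omega^i_{X/\Lambda})$ whose support has codimension
at least two in $\Spec\Lambda$ is killed by $C_{d,i}$.
\end{corollary}

For classes of a given degree the dimension plays no role.

\begin{theorem}[Degeneration in a fixed degree]\label{thm:degree}
Let $\Lambda$ be a smooth $\Z$-algebra and let $X$ be smooth and proper over
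$\Lambda$. Let $\Lambda'$ be any $\Lambda$-algebra, and put
$X'=X\otimes_\Lambda\Lambda'$. For $i,j\ge0$, the cokernel of
\[
 H^{i+j}(X',\Omega^{\ge i}_{X'/\Lambda'})\longrightarrow
 H^j(X',\Omega^i_{X'/\Lambda'})
\]
is killed by $T_{i+j}\,i!\,j!$. In particular this integer kills the
differential $d_r$ on $E_r^{i,j}$ for every $r\ge1$.
\end{theorem}

Both theorems hold with $\Z$ replaced by the ring of integers of a number
field or of a $p$-adic field. The constants then involve the different
(Theorems~\ref{thm:local} and~\ref{thm:global}). Over $W(k)$ they are again
those of \eqref{eq:constant}.

The denominators must grow rapidly. Let $c(d)$ be the least positive integer
that kills $\kappa_i$ for all $\Lambda$, $X$ and $i$ as in
Theorem~\ref{thm:main}.

\begin{theorem}[Growth of the denominators]\label{thm:growth}
For every $d\ge0$ one has
\[
 \prod_{p\ \mathrm{prime}}p^{\lfloor d/(p+2)\rfloor}\ \Big|\ c(d)
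 \ \Big|\ T_d\,d!.
\]
Consequently $d\log d-O(d)\le\log c(d)\le2d\log d+O(d)$.
\end{theorem}

Thus the exponent of each prime in $c(d)$ grows linearly with $d$. We do not
determine its exact value (Question~\ref{question:optimal}).

\subsection{The denominators and the proof}

We work one prime at a time, over a Breuil--Kisin prism $(A,(E))$. Let $M$
be the prismatic cohomology of $X$ and let $N^\bullet$ be the Nygaard
filtration on $N^0=\varphi^*M$. There are maps
\[
 \varphi^*M=N^0\longrightarrow N^1\longrightarrow\cdots
 \longrightarrow N^d\simeq M
\]
induced by multiplication by $E$, and the cofibre of $N^{i-1}\to N^i$ is
$F^i$. It is therefore enough to lift a multiple of a Hodge class from
$\bF^i$ to $N^i$.

We do this in three steps, one for each factor of $C_{d,i}$. First we lift
the class to $N^i/N^{i+1}$. The obstructions have weights $1,\ldots,i$ for
the Sen operator, and they cost $i!$. Next we send the class to
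$N^d/N^{d+1}\simeq M/E$ and lift it to $M$. The obstruction is an
$E$-torsion class in the cohomology of $M$. Iterating the inverse of
Frobenius shows that it is killed by an element of $p$-adic valuation at
most
\[
 \frac dp+\frac d{p^2}+\frac d{p^3}+\cdots=\frac d{p-1},
\]
and this produces the Todd number. Finally we bring the class back from
$N^d$ to $N^i$. The successive obstructions lie in de Rham cohomology, which
has weight zero. The class itself has been twisted to weight
$d-i,\ldots,1$, and this costs $(d-i)!$. All three steps work with
coefficients in an arbitrary complex on the base. Taking the dual of $\bF^i$
as coefficients turns the lifting of classes into the morphism $\theta_i$.

Section~\ref{sec:preliminaries} states the facts about prismatic cohomology
that we use. Sections~\ref{sec:frobenius} and~\ref{sec:weights} give the
Todd number and the factorials, and Section~\ref{sec:decomposition} combines
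them. The lower bound is proved in Section~\ref{sec:examples}. Starting from
Petrov's example, we use a hypersurface section to move the failure of
degeneration from torsion classes to classes of infinite order, where it
accumulates under products.

\section{Preliminaries}\label{sec:preliminaries}

Tensor products of complexes are derived. Fibres, cofibres and fibre
products of complexes are taken in the derived $\infty$-category.

\subsection{Conventions}\label{sec:conventions}

Let $V$ be a complete discrete valuation ring of characteristic zero with
perfect residue field $k$ of characteristic $p$. Choose a uniformizer $\pi$,
with monic Eisenstein polynomial $E\in W(k)[u]$ of degree $e$. Put
\begin{equation}\label{eq:local-constants}
 D=E'(\pi),\qquad \tau_w=\pi^{\lfloor we/(p-1)\rfloor},\qquad
 \gamma_{w,i}=\tau_w\,i!\,(w-i)!\,D^w .
\end{equation}
The element $D$ generates the different of $V$ over $W(k)$. If $e=1$, then
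$D=1$ and $\gamma_{w,i}$ is a unit multiple of $C_{w,i}$.

Let $R_0$ be the $p$-adic completion of an \'etale
$W(k)[x_1,\ldots,x_m]$-algebra, and put
\[
 R=R_0\otimes_{W(k)}V,\qquad A=R_0[[u]],\qquad I=(E)\subset A .
\]
Then $A/I=R$. Let $\varphi$ be the Frobenius lift on $R_0$ and on $A$ that
raises the $x_a$ and $u$ to the $p$th power. The ring $A$ is Noetherian and
flat over $R_0$, and $(A,I)$ is a bounded prism. For $r\ge0$,
\begin{equation}\label{eq:basis}
 A=\bigoplus_{0\le\alpha_1,\ldots,\alpha_m,\,b<p^r}
 \varphi^r(A)\,x^\alpha u^b .
\end{equation}
In particular $\varphi$ is finite free, and the same is true on $R_0$. For a
complex $U$ of $A$-modules put $U\{c\}=I^c\otimes_AU$. We identify $U\{c\}$
with $U$ by means of $E^c$ whenever the prism is fixed. For $L\in D(R_0)$ put
$U_L=U\otimes_{R_0}L$.

Until Subsection~\ref{sec:global}, $X$ is a smooth proper $R$-scheme of
relative dimension at most $d$. The complexes $F^i$ and $\bF^i$ are formed
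over $R$. They are unchanged if $X$ is replaced by its $p$-adic completion.
Let $M$ be the prismatic cohomology of this completion relative to $(A,I)$.
We use the following results of Bhatt--Scholze
\cite[Theorems~1.8 and~15.3]{BS} and Bhatt--Lurie
\cite[\S\S5.1--5.2, in particular Proposition~5.1.1 and
Corollary~5.2.8]{BL}.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The complex $M$ is perfect over $A$, and its formation commutes with
base change along maps of bounded prisms.
\item There is a decreasing filtration $N^\bullet$, with $N^a=\varphi^*M$
for $a\le0$, which is a module over the $I$-adic filtration of $A$. It fits
into a fibre sequence of filtered complexes
\begin{equation}\label{eq:nygaard}
 N^{\bullet-1}\{1\}\xrightarrow{\ s\ }N^\bullet\longrightarrow F^\bullet,
\end{equation}
where $s$ is given by the module structure. This sequence is defined over
every bounded prism and is functorial in the prism and the formal scheme.
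\item The Frobenius gives a filtered map $N^\bullet\to M\{\bullet\}$. On the
$a$th graded piece it is the $a$th step of the conjugate filtration of
Hodge--Tate cohomology. In particular it is an equivalence on that graded
piece for $a\ge d$.
\end{enumerate}

Write $t\colon N^{a+1}\to N^a$ for the transition map and $\bN^a$ for its
cofibre. Both $st$ and $ts$ are multiplication by $E$. The graded pieces of
\eqref{eq:nygaard} are fibre sequences
\begin{equation}\label{eq:graded}
 \bN^{a-1}\{1\}\xrightarrow{\ s\ }\bN^a\longrightarrow\bF^a,
 \qquad \bN^{-1}=0 .
\end{equation}
All these complexes are perfect over $A$, by (P1) and induction on $a$. For
$a\ge d$ the map $s\colon N^a\to N^{a+1}$ is an equivalence, since
$F^{a+1}=0$. Hence $\bN^a\simeq N^a\otimes_AR$, and (P3) and Nakayama's
lemma give
\begin{equation}\label{eq:stable}
 N^a\simeq M,\qquad \bN^a\simeq M\otimes_AR\qquad(a\ge d).
\end{equation}

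\subsection{Constant complexes}

Let $S$ be a commutative ring. We call a complex of $S$-modules
\emph{constant} if it is equivalent to $P\otimes_\Z S$ for a perfect complex
$P$ of abelian groups. For a perfect complex $U$ over $S$ put
\[
 \fa(U)=\{a\in S: a\id_U\text{ factors through a constant complex}\}.
\]
This is an ideal, because a finite sum of constant complexes is constant.

\begin{lemma}\label{lem:constant}
Let $U$ and $U'$ be perfect complexes over $S$.
\begin{enumerate}
\item If $b\id_U$ factors through $U'$, then $b\,\fa(U')\subset\fa(U)$.
\item If $S\to S'$ is flat, then $\fa(U\otimes_SS')=\fa(U)S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by composing the factorizations. For (b), let
$J\subset\End(U)$ be the sum over all $P$ of the images of the composition
maps
\[
 \Hom(P\otimes_\Z S,U)\otimes_S\Hom(U,P\otimes_\Z S)\longrightarrow\End(U).
\]
Then $\fa(U)$ is the kernel of $S\to\End(U)/J$. Modules of morphisms between
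perfect complexes commute with flat base change, and so do images, sums and
kernels.
\end{proof}

\section{Frobenius and the Todd numbers}\label{sec:frobenius}

The purpose of this section is to lift classes from $\bN^w$ to $N^w$. We say
that a triple $(L,n,w)$, with $L\in D(R_0)$, $n\in\Z$ and $w\ge0$, is
\emph{admissible} if either $w=d$, or $L$ is an $R_0$-module and $w=n$. The
first case leads to Theorem~\ref{thm:main} and the second to
Theorem~\ref{thm:degree}.

\begin{theorem}\label{thm:todd}
\begin{enumerate}
\item The image of $\fa(M)$ in $R$ contains $\tau_d$.
\item If $(L,n,w)$ is admissible, the cokernel of
$H^n(N^w_L)\to H^n(\bN^w_L)$ is an $R$-module killed by $\tau_w$.
\end{enumerate}
\end{theorem}

The proof is given in Subsection~\ref{sec:todd-proof}. For $R=V$ and trivial
coefficients, the inclusion of annihilators \eqref{eq:annihilators} on which
part~(b) rests is due to Li and Liu \cite{LiLiu}. The idea that such an
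inclusion bounds an exponent uniformly is that of Gabber and Li
\cite{GabberLi}.

\subsection{Descent of ideals along Frobenius}

Let $\Sigma\subset A$ be the set of elements that are congruent modulo $p$
to a power of $u$. It is multiplicative and stable under $\varphi$, and it
contains $E$.

\begin{lemma}\label{lem:descent}
Let $w\ge0$, and let $\fa_0,\fa_1,\ldots$ be ideals of $A$ that contain a
common element $g\in\Sigma$ and satisfy
\[
 E^w\fa_{r+1}\subset\varphi(\fa_r)A\qquad(r\ge0).
\]
Then the image of $\fa_0$ in $R$ contains $\tau_w$.
\end{lemma}

\begin{proof}
Put $\Pi_r=\bigl(E\,\varphi(E)\cdots\varphi^{r-1}(E)\bigr)^w$. Since
$\Pi_{r+1}=E^w\varphi(\Pi_r)$, we have
$\Pi_{r+1}\fa_{r+1}\subset\varphi(\Pi_r\fa_r)A$. By induction,
\begin{equation}\label{eq:iterate}
 \Pi_r\,g\in\varphi^r(\fa_0)A\qquad(r\ge0).
\end{equation}

The polynomial $\varphi^r(E)$ is Eisenstein of degree $ep^r$. In
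$A/\varphi^r(E)$ the element $p$ is therefore a unit multiple of $u^{ep^r}$,
and $u$ lies in the Jacobson radical. It follows that an element of $A$
congruent to $u^h$ modulo $p$, with $h<ep^r$, becomes a unit multiple of
$u^h$ in this quotient. This applies to $\varphi^a(E)$ for $a<r$, with
$h=ep^a$. If $g\equiv u^{h_0}\pmod p$, it applies to $g$ for large $r$.
Put $\fb=\fa_0+I$. For large $r$, \eqref{eq:iterate} now gives
\[
 u^{c_r}\in\varphi^r(\fb)A,\qquad c_r=h_0+we\,\frac{p^r-1}{p-1}.
\]

Write $c_r=p^rq+b$ with $0\le b<p^r$, so that
$u^{c_r}=\varphi^r(u^q)\,u^b$. In the decomposition \eqref{eq:basis}, the
ideal $\varphi^r(\fb)A$ consists of the elements whose coefficients lie in
$\varphi^r(\fb)$. Hence $u^q\in\fb$. Finally $c_r/p^r$ tends to
$we/(p-1)$, so $q\le\lfloor we/(p-1)\rfloor$ for large $r$.
\end{proof}

To apply the lemma we need the element $g$. We obtain it from the fact that
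$M$ is locally constant where $E$ is invertible.

\begin{lemma}\label{lem:generic}
The ideal $\fa(M)$ meets $\Sigma$.
\end{lemma}

\begin{proof}
Let $\cE$ be the $p$-adic completion of $A[1/u]$. It is Noetherian and flat
over $A$, and $\varphi$ extends to a flat endomorphism of $\cE$. It suffices
to show that $\fa(M)\cE=\cE$, for then a power of $u$ lies in $\fa(M)+pA$.
By Lemma~\ref{lem:constant}(b), it is enough to show that $M\otimes_A\cO$ is
constant for the local ring $\cO$ of $\cE$ at each maximal ideal. Note that
$p$ lies in the maximal ideal of $\cO$ and is a nonzerodivisor.

The element $E$ is a unit of $\cE$. By \eqref{eq:stable}, the map $s^d$
therefore gives an equivalence
$\varphi^*(M\otimes_A\cE)\simeq M\otimes_A\cE$. Let $H$ be a cohomology
module of $M\otimes_A\cE$. By flatness of $\varphi$, each of the finite
$\cE/p$-modules $p^aH/p^{a+1}H$ is isomorphic to its Frobenius pullback. Its
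Fitting ideals are equal to their Frobenius powers, hence are idempotent.
Thus $p^aH/p^{a+1}H$ is locally free over $\cE/p$.

We claim that a finite $\cO$-module $H$ for which all the $p^aH/p^{a+1}H$
are free over $\cO/p$ is a direct sum of modules $\cO$ and $\cO/p^a$. Write
$H=\cO^r/K$ with $r$ minimal. Since $H/p$ is free, $K=pK'$ for a submodule
$K'\subset\cO^r$, and then $pH\cong\cO^r/K'$. If $H$ has no $p$-torsion,
then $K'=K=pK'$, so $K=0$ and $H$ is free. In general we use induction on the
exponent of the $p$-power torsion. By the claim for $pH$, there is a basis
of $\cO^r$ in which $K'$ is a direct sum of ideals $(0)$ and $(p^a)$ with
$a\ge0$. The same is then true of $K$, and the claim follows.

The cohomology modules of $M\otimes_A\cO$ thus have projective dimension at
most one. The complex is therefore the sum of their shifts, and each of
these is constant.
\end{proof}

\begin{lemma}\label{lem:sigma}
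For every $L\in D(R_0)$, the ideal $\fa(M)$ kills the $\Sigma$-torsion of
$H^*(M_L)$.
\end{lemma}

\begin{proof}
Multiplication by an element of $\fa(M)$ on $H^n(M_L)$ factors through a
module
\[
 H^n(P\otimes_\Z A\otimes_{R_0}L)=H^n(P\otimes_\Z L)\otimes_{R_0}A .
\]
Let $g\in\Sigma$. By Weierstrass division, $g$ is a nonzerodivisor and $A/g$
is finite free over $R_0$. Hence $g$ acts injectively on $H\otimes_{R_0}A$
for every $R_0$-module $H$.
\end{proof}

\subsection{The lifting obstruction}\label{sec:todd-proof}

\begin{proof}[Proof of Theorem~\ref{thm:todd}]
(a) The composite $t^ds^d\colon N^0\to N^d\to N^0$ is $E^d$. By
\eqref{eq:stable} and Lemma~\ref{lem:constant},
\[
 E^d\fa(M)\subset\fa(\varphi^*M)=\varphi(\fa(M))A .
\]
Apply Lemma~\ref{lem:descent} with $\fa_r=\fa(M)$ for all $r$, using
Lemma~\ref{lem:generic}.

(b) The cokernel is the kernel of $t$ on $H^{n+1}(N^{w+1}_L)$. It is killed
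by $st=E$, so it is an $R$-module. If $w=d$, it is a submodule of
$H^{n+1}(M_L)$ by \eqref{eq:stable}. It is then killed by $\fa(M)$ by
Lemma~\ref{lem:sigma}, and the assertion follows from (a).

Now let $L$ be a module and $w=n$. For any $R_0$-module $L'$, the complex
$F^a_{L'}$ has no cohomology in degrees less than $a$, because the sheaves
$\Omega^b_{X/R}$ are flat over $R_0$. By \eqref{eq:nygaard}, the map
$s\colon H^{n+1}(N^a_{L'})\to H^{n+1}(N^{a+1}_{L'})$ is therefore injective
for $a\ge n$. With \eqref{eq:stable} this gives injections of $A$-modules
\begin{equation}\label{eq:injections}
 H^{n+1}(N^n_{L'})\hookrightarrow H^{n+1}(N^{n+1}_{L'})
 \hookrightarrow H^{n+1}(M_{L'}).
\end{equation}

Let $L_r$ be the pullback of $L$ by $\varphi^r\colon R_0\to R_0$. Let $\fT_r$
be the $\Sigma$-torsion submodule of $H^{n+1}(M_{L_r})$, and put
$\fa_r=\Ann_A\fT_r$. By \eqref{eq:injections}, the cokernel under
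consideration embeds in $\fT_0$. By Lemmas~\ref{lem:generic}
and~\ref{lem:sigma}, the ideals $\fa_r$ contain a common element
$g\in\Sigma$.

Since $\varphi$ is finite free, $\varphi^*\fT_r$ is a submodule of
\[
 \varphi^*H^{n+1}(M_{L_r})=H^{n+1}(N^0_{L_{r+1}})
\]
with annihilator $\varphi(\fa_r)A$. In particular it is killed by
$\varphi(g)\in\Sigma$. By \eqref{eq:injections}, its image under $s^n$
embeds in $\fT_{r+1}$, and so it is killed by $\fa_{r+1}$. Applying $t^n$ we
find that $E^n\fa_{r+1}$ kills $\varphi^*\fT_r$. Thus
\begin{equation}\label{eq:annihilators}
 E^n\fa_{r+1}\subset\varphi(\fa_r)A,
\end{equation}
and Lemma~\ref{lem:descent} shows that the image of $\fa_0$ in $R$ contains
$\tau_n$.
\end{proof}

\begin{unnumberedremark}
Before rounding, the valuation of $\tau_w$ is that of $(\zeta_p-1)^w$. The
same loss occurs when the comparison of $A_{\mathrm{inf}}$-cohomology with
\'etale cohomology in \cite{BMS} is specialized to the Hodge--Tate point.
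\end{unnumberedremark}

\section{Weights and the factorials}\label{sec:weights}

De Rham cohomology depends only on $X/R$, while the twist $\{1\}$ depends on
the prism. We detect this difference by an infinitesimal change of the
coordinate $u$. The operator obtained in this way is the Sen operator of
\cite{Drinfeld,BL}. Its relation with the Nygaard filtration is studied in
\cite{Bhatt,GaoLiu}. We need only a consequence for images of maps, which we
prove directly.

\subsection{A second coordinate}

Give $A[u']$ the $\delta$-structure with $\delta(u')=0$. Let $B$ be the
$(p,E)$-adic completion of the $\delta$-ring
\[
 B_0=A[u']\{z\}/(Ez-u'+u)_\delta .
\]
By \cite[Proposition~3.13 and Lemma~3.7]{BS}, $(B,IB)$ is a bounded prism
which is $(p,E)$-completely flat over $A$. Since $A$ is Noetherian, $B$ is
flat over $A$ \cite[Tag~0912]{Stacks}. Let $\iota_1\colon A\to B$ be the
structure map, and let $\iota_2\colon A\to B$ be the continuous
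$R_0$-algebra map with $\iota_2(u)=u'=u+Ez$. Both are maps of prisms, and
they induce the same map $R\to\overline B=B/IB$. Taylor's formula gives
\begin{equation}\label{eq:lambda}
 \iota_2(E)=\lambda E,\qquad\lambda\equiv1+E'(u)z\pmod E .
\end{equation}
We always regard $B$ as an $A$-algebra through $\iota_1$.

\begin{lemma}\label{lem:tangent}
There is an $R$-algebra map $\overline B\to R[\epsilon]/(\epsilon^2)$ that
sends $\lambda$ to $1+D\epsilon$.
\end{lemma}

\begin{proof}
Put $R'=R[\epsilon]/(\epsilon^2)$. The ring map $A\to R\subset R'$ lifts to
a $\delta$-map $f\colon A\to W(R')$, and we extend $f$ to $A[u']$ by
$f(u')=f(u)$. Since $E$ maps to zero in $R'$, the Witt vector $f(E)$ is the
Verschiebung of some $y$. Then $f(E)[\epsilon]$ is the Verschiebung of
$y[\epsilon^p]=0$. Thus $z\mapsto[\epsilon]$ extends $f$ to a $\delta$-map
$B_0\to W(R')$. Its zeroth component is a ring map $B_0\to R'$ that kills
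$E$ and sends $z$ to $\epsilon$. As $R'$ is $p$-adically complete, it
induces a map on $\overline B$. The value on $\lambda$ is given by
\eqref{eq:lambda}.
\end{proof}

The base change of $X$ to $\overline B$ has its own sequence
\eqref{eq:nygaard} over $B$. By (P2), each $\iota_\nu$ induces a semilinear
map from the sequence over $A$ to the sequence over $B$. On $F^\bullet$ the
two maps coincide, as both are pullback along $R\to\overline B$.

We call a complex or a map \emph{natural} if it is obtained from
\eqref{eq:nygaard} by twists, shifts and finite limits. A natural complex
$U$ has a counterpart $U^B$ over $B$ and two $R_0$-linear maps
$\iota_1,\iota_2\colon U\to U^B$, which commute with natural maps. The
linearization $U\otimes_AB\to U^B$ of $\iota_1$ is an equivalence. Indeed,
this holds for $N^0$ by (P1) and for the $F^a$ by base change, and the other
cases follow from \eqref{eq:nygaard}. No completion is needed, because all
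the complexes are perfect. By flatness,
\begin{equation}\label{eq:base-change}
 H^n(U^B_L)=H^n(U_L)\otimes_AB\qquad(L\in D(R_0)).
\end{equation}
We say that a natural complex has \emph{weight} $c$ if it is a shift of
$F^a\{c\}$ or of $\bF^a\{c\}$ for some $a$. On the cohomology of such a
complex, with coefficients in $L$, \eqref{eq:lambda} gives
\begin{equation}\label{eq:weight}
 \iota_2=\lambda^c\iota_1 .
\end{equation}

\subsection{Lifting across a quotient of another weight}

Fix $i\ge0$, $n\in\Z$ and $L\in D(R_0)$, and put $H=H^n(\bF^i_L)$. If $U$ is
a natural complex with a given natural map to $\bF^i\{c\}$, write
$\langle U\rangle\subset H$ for the image of $H^n(U_L)$, the twist being
trivialized by $E^c$. It is an $R$-submodule of $H$, and
$\langle U\{1\}\rangle=\langle U\rangle$.

\begin{lemma}\label{lem:weight}
Let $U'\to U\to U''$ be a fibre sequence of natural complexes, with $U''$ of
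weight $c''\ge0$. Let $\rho\colon U\to\bF^i\{c\}$ be a natural map, with
$c\ge0$. Then
\[
 (c-c'')\,D\,\langle U\rangle\subset\langle U'\rangle .
\]
\end{lemma}

\begin{proof}
Let $v\in H^n(U_L)$ and $x=\rho(v)\in H$. By \eqref{eq:weight}, the class
$\iota_2v-\lambda^{c''}\iota_1v$ has zero image in $H^n((U'')^B_L)$. It
therefore comes from $H^n((U')^B_L)$. By \eqref{eq:weight} again, its image
under $\rho$ is $x\otimes(\lambda^c-\lambda^{c''})$. In view of
\eqref{eq:base-change},
\[
 x\otimes(\lambda^c-\lambda^{c''})=0\quad\text{in }
 (H/\langle U'\rangle)\otimes_R\overline B .
\]
Apply the map of Lemma~\ref{lem:tangent} and take the coefficient of
$\epsilon$.
\end{proof}

For $a\ge i$, the map $s^{a-i}\colon\bN^i\{a-i\}\to\bN^a$ defines natural
complexes
\begin{equation}\label{eq:PK}
 P_a=N^a\times_{\bN^a}\bN^i\{a-i\},\qquad
 K_a=\fib\bigl(\bN^i\{a-i\}\to\bN^a\bigr).
\end{equation}
Both map to $\bN^i\{a-i\}$ and hence to $\bF^i\{a-i\}$. We have $P_i=N^i$
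and $K_i=0$.

\begin{proposition}\label{prop:factorials}
For every $w\ge i$ one has
\begin{enumerate}
\item $i!\,D^iH\subset\langle\bN^i\rangle$;
\item $(w-i)!\,D^{w-i}\langle P_w\rangle\subset\langle N^i\rangle$;
\item $(w-i)!\,D^{w-i}\langle K_w\rangle=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $0\le b\le i$ put $Q_b=\cofib(\bN^{b-1}\{i-b+1\}\to\bN^i)$. By
\eqref{eq:graded} we have $Q_0=\bN^i$ and $Q_i=\bF^i$, and there are fibre
sequences
\[
 Q_b\longrightarrow Q_{b+1}\longrightarrow\bF^b\{i-b\}[1]\qquad(0\le b<i).
\]
Lemma~\ref{lem:weight}, with $c=0$ and $c''=i-b$, gives
$(i-b)D\langle Q_{b+1}\rangle\subset\langle Q_b\rangle$. Take the product
over $b$.

(b) For $a>i$ the map $s$ induces a map $P_{a-1}\{1\}\to P_a$ over
$\bN^i\{a-i\}$. On the fibres of the projections to $\bN^i\{a-i\}$ it is
$s\colon N^a\{1\}\to N^{a+1}$. Thus \eqref{eq:nygaard} gives a fibre
sequence
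\[
 P_{a-1}\{1\}\longrightarrow P_a\longrightarrow F^{a+1}.
\]
Lemma~\ref{lem:weight}, with $c=a-i$ and $c''=0$, gives
$(a-i)D\langle P_a\rangle\subset\langle P_{a-1}\rangle$. Take the product
over $i<a\le w$.

(c) By \eqref{eq:graded} there are fibre sequences
$K_{a-1}\{1\}\to K_a\to\bF^a[-1]$ for $a>i$. The last term has weight zero,
and we conclude as in (b).
\end{proof}

\section{The integral decomposition}\label{sec:decomposition}

\subsection{The local theorem}

\begin{proposition}\label{prop:lifting}
Let $L\in D(R_0)$ and $n\in\Z$.
\begin{enumerate}
\item If $(L,n,w)$ is admissible and $0\le i\le w$, then $\gamma_{w,i}$
kills the cokernel of $H^n(F^i_L)\to H^n(\bF^i_L)$.
\item Let $g\colon L\to L'$ be a morphism in $D(R_0)$ that is zero in
$D(\Z)$. For $0\le i\le d$, the induced map
$H^n(\bF^i_L)\to H^n(\bF^i_{L'})$ is killed by $\gamma_{d,i}$.
\end{enumerate}
\end{proposition}

\begin{proof}
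Let $x\in H^n(\bF^i_L)$. By Proposition~\ref{prop:factorials}(a), the class
$i!\,D^ix$ is the image of some $y\in H^n(\bN^i_L)$.

(a) Let $a\in A$ be a lift of $\tau_w$. By Theorem~\ref{thm:todd}(b), the
class $s^{w-i}(ay)$ lifts to $H^n(N^w_L)$. Hence $ay$ lifts to
$H^n((P_w)_L)$, and $\tau_w\,i!\,D^ix\in\langle P_w\rangle$. By
Proposition~\ref{prop:factorials}(b), the class $\gamma_{w,i}x$ lifts to
$H^n(N^i_L)$. It remains to observe that $N^i\to\bF^i$ factors through
$F^i$.

(b) By Theorem~\ref{thm:todd}(a), $\tau_d$ has a lift $a\in\fa(M)$. By
\eqref{eq:stable}, multiplication by $a$ on $\bN^d$ factors $A$-linearly
through a complex $P\otimes_\Z R$. Since $R$ is free of rank $e$ over $R_0$,
the map $(P\otimes_\Z R)\otimes_{R_0}g$ is the sum of $e$ copies of
$P\otimes_\Z g$, and so it is zero on cohomology. Therefore
$s^{d-i}(a\,g(y))=0$ in $H^n(\bN^d_{L'})$. This means that $a\,g(y)$ lifts
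to $H^n((K_d)_{L'})$. Proposition~\ref{prop:factorials}(c), with
coefficients in $L'$, gives $\gamma_{d,i}\,g(x)=0$.
\end{proof}

The coefficients have so far been taken over $R_0$, the subring on which
$\iota_1$ and $\iota_2$ agree. One more factor $D$ allows coefficients over
$R$.

\begin{theorem}\label{thm:local}
Let $R$ and $X$ be as in Subsection~\ref{sec:conventions}.
\begin{enumerate}
\item Let $L\in D(R)$, $n\in\Z$ and $0\le i\le w$. Suppose that $w=d$, or
that $L$ is a module and $w=n$. Then $\gamma_{w,i}D$ kills the cokernel of
\[
 H^n(F^i\otimes_RL)\longrightarrow H^n(\bF^i\otimes_RL).
\]
\item For $0\le i\le d$ one has $\gamma_{d,i}D\,\kappa_i=0$ and
$\gamma_{d,i}D\in\fa(\bF^i)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $R\otimes_{R_0}R=R_0[u_1,u_2]/(E(u_1),E(u_2))$. The element
\[
 \frac{E(u_1)-E(u_2)}{u_1-u_2}
\]
is killed by $u_1-u_2$. It defines a map of bimodules
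$R\to R\otimes_{R_0}R$ whose composite with the multiplication is $D$. For
$U,L\in D(R)$, the cokernel of the natural map
\[
 \mu\colon H^n(U\otimes_{R_0}L)\longrightarrow H^n(U\otimes_RL)
\]
is therefore killed by $D$. Part (a) now follows from
Proposition~\ref{prop:lifting}(a).

For (b), let $L$ be the $R$-linear dual of the perfect complex $\bF^i$, so
that $H^0(U\otimes_RL)=\Hom(\bF^i,U)$. By (a) with $n=0$ and $w=d$, the
morphism $\gamma_{d,i}D\id$ lifts to $F^i$. Thus
$\gamma_{d,i}D\,\kappa_i=0$.

Next choose $x\in H^0(\bF^i_L)$ with $\mu(x)=D\id$, and form the triangle
\[
 R_0\otimes_\Z L\longrightarrow L\xrightarrow{\ g\ }L'
\]
in $D(R_0)$. The first map has a section in $D(\Z)$, so $g$ is zero in
$D(\Z)$. By Proposition~\ref{prop:lifting}(b), $\gamma_{d,i}x$ comes from
$H^0(\bF^i\otimes_\Z L)$. As a complex of abelian groups, $L$ is a filtered
colimit of perfect complexes. Hence $\gamma_{d,i}x$ comes from a class in
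$H^0(\bF^i\otimes_\Z P)$, for some perfect $P$ and some map $P\to L$ in
$D(\Z)$. The map $P\to L$ and this class correspond by duality to morphisms
\[
 \bF^i\longrightarrow P^\vee\otimes_\Z R\longrightarrow\bF^i
\]
in $D(R)$, where $P^\vee$ is the $\Z$-linear dual of $P$. Their composite is
$\mu(\gamma_{d,i}x)=\gamma_{d,i}D\id$.
\end{proof}

Taking $R=V$ gives the results for smooth proper schemes over a complete
discrete valuation ring of mixed characteristic with perfect residue field.

\subsection{Rings of integers}\label{sec:global}

Let $K$ be a number field, with ring of integers $\cO_K$ and different
$\mathfrak D$. For a prime $\mathfrak p$ of $\cO_K$ above $p$, let
$e_{\mathfrak p}$ be its ramification index. For $0\le i\le w$ define the
ideal
\[
 \fc_{w,i}=i!\,(w-i)!\ \mathfrak D^{w+1}\prod_{\mathfrak p}
 \mathfrak p^{\lfloor we_{\mathfrak p}/(p-1)\rfloor}.
\]
For $K=\Q$ it is generated by $C_{w,i}$.

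\begin{theorem}\label{thm:global}
Let $\Lambda$ be a smooth $\cO_K$-algebra, and let $X$ be smooth and proper
over $\Lambda$ of relative dimension at most $d$.
\begin{enumerate}
\item For $0\le i\le d$ one has $\fc_{d,i}\,\kappa_i=0$ and
$\fc_{d,i}\Lambda\subset\fa(\bF^i)$.
\item For $0\le i\le n$ and every $\Lambda$-module $L$, the ideal
$\fc_{n,i}$ kills the cokernel of
$H^n(F^i\otimes_\Lambda L)\to H^n(\bF^i\otimes_\Lambda L)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathfrak m$ be a maximal ideal of $\Lambda$. Since $\Lambda$ is of
finite type over $\Z$, the ideal $\mathfrak m$ lies over a nonzero prime
$\mathfrak p$ of $\cO_K$. Let $V$ be the completion of $\cO_K$ at
$\mathfrak p$. Choose $h\notin\mathfrak m$ such that $\Lambda[1/h]$ is
\'etale over a polynomial ring over $\cO_K$, and let $R$ be the
$\mathfrak p$-adic completion of $\Lambda[1/h]$. By the uniqueness of lifts
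of \'etale algebras, $R$ has the form $R_0\otimes_{W(k)}V$ of
Subsection~\ref{sec:conventions}. Moreover $\fc_{w,i}V=(\gamma_{w,i}D)$.

The ring $R$ is flat over $\Lambda$ and $\mathfrak mR\ne R$. As
$\mathfrak m$ varies, these rings therefore detect the vanishing of
$\Lambda$-modules. The theorem asserts that $\fc_{d,i}$ kills the modules
\[
 \Lambda\kappa_i\subset\Hom(\bF^i,F^{i+1}[1])\qquad\text{and}\qquad
 \Lambda/\fa(\bF^i),
\]
and that $\fc_{n,i}$ kills the cokernel in (b). These three modules commute
with flat base change, the second by Lemma~\ref{lem:constant}(b). The
assertions now follow from Theorem~\ref{thm:local}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:degree}]
Take $K=\Q$. Theorem~\ref{thm:main} is part (a) of
Theorem~\ref{thm:global}, in view of the triangle \eqref{eq:attaching}. The
complexes $F^i$ and $\bF^i$ commute with derived base change, so
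Theorem~\ref{thm:degree} is part (b) with $L=\Lambda'$ and $n=i+j$. A class
that lifts to the cohomology of $\Omega^{\ge i}$ is a permanent cycle, which
gives the assertion about the differentials.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:support}]
The cohomology modules of a constant complex over $\Lambda$ are sums of
modules $\Lambda/m$ with $m\in\Z$. Since $\Lambda$ is regular, their
associated primes have height at most one. An element supported in
codimension at least two has zero image in such a module, and
Theorem~\ref{thm:main}(b) applies.
\end{proof}

\section{Examples and optimal coefficients}\label{sec:examples}

Fix a prime $p$, and put $k=\overline\Fp$ and $W=W(k)$. In this section all
schemes are connected, smooth and projective over $W$, and dimension means
relative dimension. We write $F^i(X)$ and $\bF^i(X)$ to indicate the scheme,
and we put $F^{<i}=F^0/F^i$. Our starting point is the following theorem.

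\begin{theorem}[Petrov \cite{Petrov}]\label{thm:petrov}
There is a smooth projective $W$-scheme of dimension $p+1$ such that the
Hodge--de Rham spectral sequence of its special fibre does not degenerate at
the first page.
\end{theorem}

A class of order $p$ still has order at most $p$ after taking products, so
torsion classes do not by themselves give larger denominators. We first
construct a scheme on which the Hodge and de Rham lattices differ modulo
torsion. We then take its powers.

\subsection{Hypersurface sections}

We use the following standard form of the Lefschetz theorem.

\begin{lemma}\label{lem:lefschetz}
Let $X$ have dimension $r+1\ge2$, and let $\mathcal L$ be an ample line
bundle on $X$. For every sufficiently large multiple $m$ of $p$ there is a
smooth divisor $Y\in|\mathcal L^m|$, and it has the following properties.
\begin{enumerate}
\item For $U=\bF^i$ or $U=F^{<i}$, the restriction
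$H^a(U(X))\to H^a(U(Y))$ is injective with torsion-free cokernel for
$a\le r$.
\item Every class in $H^{r+1}(F^i(X))$ that is killed by $p$ restricts to
zero on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bertini's theorem on the special fibre gives $Y$. We first work on the
special fibre. For $m$ large, Serre vanishing gives
$H^b(\Omega^a_X(lY))=0$ for all $a$ and all $b,l\ge1$. The middle term of
\[
 0\to\Omega^a_Y(lY)\to\Omega^{a+1}_X((l+1)Y)|_Y
 \to\Omega^{a+1}_Y((l+1)Y)\to0
\]
then has no higher cohomology for $l\ge1$. Induction on $b$ gives
$H^b(\Omega^a_Y(lY))=0$ for $a+b>r$ and $l\ge1$. The sheaf
$\Omega^a_X(\log Y)$ is the kernel of the surjection
$\Omega^a_X(Y)\to\Omega^a_Y(Y)$. This proves the first of the following
statements, and the second is its Serre dual:
\begin{equation}\label{eq:vanishing}
 \begin{aligned}
 H^b\bigl(\Omega^a_X(\log Y)\bigr)&=0&&(a+b>r+1),\\
 H^b\bigl(\Omega^a_X(\log Y)(-Y)\bigr)&=0&&(a+b<r+1).
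 \end{aligned}
\end{equation}

We return to $W$. The kernel of $\Omega^a_X\to\Omega^a_Y$ is
$\Omega^a_X(\log Y)(-Y)$. By \eqref{eq:vanishing}, the cone of
$U(X)\to U(Y)$ is represented by a complex of finite free $W$-modules in
degrees at least $r$. This proves (a).

For (b), consider the residue sequence
\[
 0\to\Omega_X^{\ge i+1}\to\Omega_X^{\ge i+1}(\log Y)
 \to\Omega_Y^{\ge i}[-1]\to0 .
\]
Its connecting map $H^{r+1}(F^i(Y))\to H^{r+3}(F^{i+1}(X))$ is injective by
\eqref{eq:vanishing}. The connecting maps are linear over the cohomology of
the filtered de Rham algebra of $X$, and they send $1$ to
$\pm c_1(\cO(Y))\in H^2(F^1(X))$. The restriction of a class $\alpha$ is
therefore sent to $\pm m\,c_1(\mathcal L)\,\alpha$, which is zero if
$p\alpha=0$.
\end{proof}

\begin{lemma}\label{lem:torsion-example}
There are integers $i$ and $n$ with $2\le n\le p+2$, a scheme $X$ of
dimension $n+1$, and a class $b\in H^n(F^{<i}(X))$ with $pb=0$ that does not
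lift to $H^n(F^{<i+1}(X))$.
\end{lemma}

\begin{proof}
Let $X_1$ be given by Theorem~\ref{thm:petrov}. On its special fibre, let
$\varrho_a$ be the sum of the ranks of the differentials with source in
total degree $a$. The difference between the dimensions of Hodge and de Rham
cohomology in degree $a$ is $\varrho_{a-1}+\varrho_a$. By Serre and
Poincar\'e duality, it is invariant under $a\mapsto2p+2-a$. If $\varrho_a$
vanished for all $a\le p$, it would therefore vanish for all $a$. Hence there
are $a\le p$, an index $i$, and a class $v_1\in H^a(F^{<i}(X_1)/p)$ whose
image
\[
 x_1=\partial v_1\in H^{a+1}(\bF^i(X_1)/p)
\]
is nonzero. Here $\partial$ denotes the connecting map of
$\bF^i\to F^{<i+1}\to F^{<i}$.

Let $Z$ be a Godeaux--Serre threefold over $W$, the quotient of a smooth
complete intersection by a free action of $\Z/p$
\cite[\S4.2]{Raynaud}. In degrees at most two, the cohomology of
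$\cO_Z/p^l$ is the group cohomology of $\Z/p$ with coefficients in $W/p^l$.
The class of the covering gives an element $\eta\in H^1(F^0(Z)/p)$. Its
image $\bar\eta\in H^1(Z_k,\cO)$ has nonzero Bockstein in $H^2(Z_k,\cO)$.

Put $n=a+2$ and $v=v_1\times\eta\in H^{n-1}(F^{<i}(X_1\times Z)/p)$. Then
$\partial v=x_1\times\bar\eta$. By the K\"unneth formula and the Leibniz
rule, the Bockstein of $\partial v$ is nonzero modulo $p$. Let
$b\in H^n(F^{<i}(X_1\times Z))$ be the integral Bockstein of $v$. Then
$pb=0$. Up to sign $\partial b$ is the integral Bockstein of $\partial v$,
so it is a nonzero element of $H^{n+1}(\bF^i(X_1\times Z))$.

The dimension of $X_1\times Z$ is $p+4>n+1$. Take successive hypersurface
sections as in Lemma~\ref{lem:lefschetz} until the dimension is $n+1$. By
part (a) of that lemma, $\partial b$ remains nonzero.
\end{proof}

\begin{proposition}\label{prop:lattices}
There are a scheme $Y$ of dimension $n\le p+2$, an index $i$, and a class
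$z\in H^n(F^i(Y))$ with the following properties.
\begin{enumerate}
\item The image of $z$ in $H^n_{\dR}(Y/W)$ is divisible by $p$.
\item The image $y$ of $z$ in $H^{n-i}(Y,\Omega^i)$ is not divisible by $p$
modulo torsion.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $X$ and $b$ as in Lemma~\ref{lem:torsion-example}, and $Y\subset X$ as
in Lemma~\ref{lem:lefschetz}. The obstruction to lifting $b$ to $F^0$ is a
class in $H^{n+1}(F^i(X))$ killed by $p$. It vanishes on $Y$, so $b|_Y$
lifts to a class $\xi\in H^n(F^0(Y))$. Since $pb=0$, the class $p\xi$ is the
image of some $z\in H^n(F^i(Y))$. This gives (a).

Suppose that $y-py_1$ is torsion for some $y_1\in H^n(\bF^i(Y))$. Let
$\xi'\in H^n(F^{<i+1}(Y))$ be the difference of the images of $\xi$ and
$y_1$. Then $\xi'$ lifts $b|_Y$. It is torsion, because $p\xi'$ is the image
of $y-py_1$. By Lemma~\ref{lem:lefschetz}(a), $\xi'$ is the restriction of a
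class on $X$, and that class lifts $b$. This contradicts the choice of $b$.
\end{proof}

\subsection{Products}

\begin{proposition}\label{prop:powers}
Let $Y$, $n$ and $i$ be as in Proposition~\ref{prop:lattices}, and let
$h\ge1$. Every integer $c$ that kills the attaching map $\kappa_{h(n-i)}$ of
$Y^h$ is divisible by $p^h$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lattices}(b), some linear form on
$H^{n-i}(Y,\Omega^i)$ takes the value $1$ on $y$. By Serre duality over $W$,
there is therefore a class $y'\in H^i(Y,\Omega^{n-i})$ with $\Tr(yy')=1$.

Put $N=hn$. The trace identifies $H^N(Y^h,\Omega^N)$ with $W$. The map from
this group to $H^{2N}_{\dR}(Y^h/W)$ is surjective, and its kernel is the
image of $d_1$. This image is torsion by Theorem~\ref{thm:local}, so the map
is an isomorphism.

If $c$ kills $\kappa_{h(n-i)}$, the class $c\,(y')^{\times h}$ lifts to some
$z'\in H^N(F^{h(n-i)}(Y^h))$. The product $z^{\times h}z'$ lies in
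\[
 H^{2N}(F^N(Y^h))=H^N(Y^h,\Omega^N).
\]
It can be computed on the graded pieces, so its trace is
$\pm c\Tr(yy')^h=\pm c$. On the other hand, its image in de Rham cohomology
is divisible by $p^h$, by Proposition~\ref{prop:lattices}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The divisibility $c(d)\mid T_d\,d!$ follows from Theorem~\ref{thm:main}(a).
For the lower bound fix $p$, put $h=\lfloor d/(p+2)\rfloor$, and suppose
that $h\ge1$. The scheme $Y^h$ has dimension at most $d$. By N\'eron
desingularization, $W$ is a filtered colimit of smooth $\Z$-algebras
\cite[Tag~07GC]{Stacks}. Hence $Y^h$ is the base change of a smooth
projective scheme of the same relative dimension over a smooth $\Z$-algebra.
The attaching maps commute with base change, so $c(d)$ kills those of $Y^h$.
Proposition~\ref{prop:powers} gives $p^h\mid c(d)$.

By the estimates of Chebyshev and Mertens, each of the three quantities
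\[
 \sum_p\Bigl\lfloor\frac d{p+2}\Bigr\rfloor\log p,\qquad
 \log T_d,\qquad \log d!
\]
is $d\log d+O(d)$. This gives the last assertion.
\end{proof}

The two bounds differ by a factor of two on the logarithmic scale. Our proof
lifts a Hodge class to the Nygaard filtration, which is more than
Theorem~\ref{thm:main} requires, and it treats the Frobenius obstruction and
the weight obstructions separately. We do not know whether both can be
extremal for the same class.

\begin{question}[Optimal coefficients]\label{question:optimal}
Determine $c(d)$. In particular, does $\log c(d)/(d\log d)$ tend to $1$?
\end{question}

\end{document}
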